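\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Pl}{Pl}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
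\newcommand{\sE}{\mathsf E}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sg}{\mathsf g}
\newcommand{\sN}{\mathsf N}
\newcommand{\Op}{O_\prec}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Glauber Dynamics on the Posterior:\\ Recovery from a Random Start via Marginal Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Boolean spike in a Wigner matrix can be weakly recovered exactly when its strength $\lambda$ exceeds $1$. Throughout this range, the posterior looks like a low-temperature spin glass near a random starting point. Guarantees for Glauber dynamics have therefore relied on a higher temperature, a warm start, or side information.

We analyze Glauber dynamics at low temperature from uniformly random spins, with no annealing, and prove three results.
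\begin{enumerate}
\item For every $\lambda>1$, the chain for the true posterior reaches constant correlation with the spike after $\Theta(n\log n)$ updates, and keeps it for $\Omega(n\log n)$ more.
\item For $1<\lambda\le 5/4$, a time average of the same chain attains the Bayes-optimal error.
\item In the Sherrington--Kirkpatrick model, at every temperature below the critical one, the chain spends most of its first $n^{1+o(1)}$ updates in \emph{marginally stable} solutions of the TAP equations, as predicted in physics.
\end{enumerate}
The third result explains the first. At the posterior temperature, a marginally stable state that is uncorrelated with the spike is strictly unstable in the direction of the spike.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A standard recipe for Bayesian inference is to write down the posterior, start from a random guess, and resample one coordinate at a time. This Markov chain, known as Glauber dynamics, usually has exponentially large mixing time in the regime where inference is possible. Still, the simulations of Decelle, Krzakala, Moore \& Zdeborov\'a \cite{DKMZ11} suggest that it can match the best message passing algorithms.

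Liu, Mohanty, Raghavendra, Rajaraman \& Wu \cite{LMRRW24} introduced \emph{locally stationary distributions} to reason about such chains before they mix. They proved that Glauber dynamics recovers a sufficiently strong planted spike, provided that it is run at a higher temperature than the posterior. They left open the following question, whose stronger form is also the starting point of Rajaraman \& Wu \cite{RW25}.

\begin{question}\label{q:main}
Does Glauber dynamics for the posterior itself recover the spike in polynomial time? Does it attain the optimal error?
\end{question}

The change of temperature is essential to these works. Until the chain has found the spike, it behaves like Glauber dynamics for the Sherrington--Kirkpatrick (SK) model, and the proofs use rapid mixing of that model. At the posterior temperature, this SK model is in its glassy phase \emph{whenever recovery is possible}. To answer Question~\ref{q:main}, one has to follow the chain through the glass.

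\subsection{Glauber dynamics at low temperature}

\begin{definition}[Spiked Wigner model]
Let $v\in\{\pm1\}^n$ be uniform. Let $W$ be an independent symmetric matrix with zero diagonal and independent $\cN(0,1/n)$ entries above it. We observe the matrix $M$ with zero diagonal and $M_{ij}=W_{ij}+\lambda v_iv_j/n$ for $i\neq j$. For $\beta>0$, let $\pi(x)\propto\exp(\frac\beta2x^\top Mx)$ on $\{\pm1\}^n$. The posterior of $v$ is $\pi$ with $\beta=\lambda$.
\end{definition}

\begin{definition}[Glauber dynamics]
The vector $x(0)$ is uniform on $\{\pm1\}^n$. Each site has a Poisson clock of rate one. When the clock of $i$ rings, $x_i$ is replaced by a random sign with mean $\tanh(\beta(Mx)_i)$. Thus a unit of time is about $n$ updates.
\end{definition}

We normalize inner products by $\ip ab=\frac1n\sum_ia_ib_i$ and $\|a\|^2=\ip aa$. The correlation with the spike and the time averages of the chain are
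\[
\mu(t)=\ip v{x(t)},\qquad m_{t,L}=\frac1L\sum_{j=0}^{L-1}x(t-j).
\]

\parhead{Weak recovery.} No estimator has nontrivial correlation with $v$ when $\lambda\le1$ \cite{DAM17}. Our main result is that Glauber dynamics on the posterior succeeds for every other $\lambda$.

\begin{restatable}{theorem}{mainweak}\label{th:weak}
Let $\lambda>1$ and $1/\lambda<\beta\le\lambda$. There are constants $c,K>0$ such that with probability $1-o(1)$:
\begin{enumerate}
\item $|\mu(t)|\le n^{-1/4}$ for all $t\le c\log n$;
\item $|\mu(t)|\ge c$ for all $t$ in some interval $\cI\subset[0,K\log n]$ of length at least $c\log n$.
\end{enumerate}
In particular, $\E|\mu(t)|=\Omega(1)$ for a uniformly random time $t\in[0,K\log n]$.
\end{restatable}

For comparison, the guarantee of \cite{LMRRW24} is also at a random time and allows any start, but needs large $\lambda$, small $\beta$, and $\widetilde\Theta(n^5)$ updates.

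\parhead{Optimal recovery.} For $\lambda>1$, let $q_*$ be the positive solution of $q=\E\tanh^2(\lambda^2q+\lambda\sqrt q\,Z)$, where $Z\sim\cN(0,1)$. The least possible mean squared error per entry in estimating $vv^\top$ tends to $1-q_*^2$ \cite{DAM17}. The estimate $mm^\top$ attains it if $|\ip vm|=\|m\|^2=q_*$.

\begin{restatable}{theorem}{mainopt}\label{th:opt}
Let $\beta=\lambda\in(1,5/4]$ and $\eps>0$. With probability $1-o(1)$, $|\mu(t)|$ is within $\eps$ of $q_*$ for all but an $\eps$ fraction of the integers $t\in\cI$. Moreover, a stopping rule that sees only $M$ and the trajectory selects $t\le K\log n$ and $L=O(1)$ such that, with probability $1-o(1)$, both $|\ip v{m_{t,L}}|$ and $\|m_{t,L}\|^2$ are within $\eps$ of $q_*$.
\end{restatable}

\parhead{Marginal stability.} Both theorems come from a description of the states that the chain visits in the glass.

\begin{definition}[TAP solutions \cite{TAP77,Ple82}]
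For $m\in[-1,1]^n$, let
\[
X(m)=\beta Mm-\beta^2(1-\|m\|^2)\,m,\qquad \Pl(m)=\frac{\beta^2}n\sum_i(1-m_i^2)^2 .
\]
We call $m$ an \emph{$\eps$-TAP solution} if $\|m-\tanh X(m)\|\le\eps$. A solution is \emph{stable} if its Plefka parameter $\Pl(m)$ is below $1$, and \emph{marginally stable} if it equals $1$.
\end{definition}

The dynamical theory of the SK model \cite{SZ82,CK94} predicts that a quench to low temperature leads to marginally stable solutions. We prove this.

\begin{restatable}{theorem}{mainmarg}\label{th:marg}
Let $\lambda=0$, $\beta>1$, $\eps>0$ and $T=n^{o(1)}$. There is a constant $L_0$ such that the following holds with probability $1-o(1)$. Among any $L_0$ consecutive integers $t\le T$, all but an $\eps$ fraction admit $L\in[1/\eps,L_0]$ for which $m_{t,L}$ is an $\eps$-TAP solution with $|\Pl(m_{t,L})-1|\le\eps$.
\end{restatable}

\begin{remark}
These results answer the first half of Question~\ref{q:main} for all $\lambda>1$, and the second half only for $\lambda\le5/4$. For larger $\lambda$, our proof shows that at most times in $\cI$ the chain is either Bayes-optimal or marginally stable, and we do not exclude the latter. We also do not prove that the correlation persists after $\cI$.
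\end{remark}

\subsection{Technical overview}

Suppose the chain fluctuates around a mean vector $m$ that is uncorrelated with $v$. A small correlation $\mu$ creates a field $\lambda\mu v_i$ at site $i$, and the spin responds with susceptibility $\beta(1-m_i^2)$. So $\mu$ should grow if $\beta\lambda\cdot\frac1n\sum_i(1-m_i^2)>1$. If $m\ne0$ is marginally stable and $\beta\le\lambda$, then indeed
\begin{equation}\label{eq:key}
\beta\lambda\cdot\frac1n\sum_i(1-m_i^2)\;>\;\beta^2\cdot\frac1n\sum_i(1-m_i^2)^2\;=\;1 .
\end{equation}
No other information about the glass is needed. The proof of this picture has four parts.

\begin{itemize}
\item \emph{Local stationarity along one trajectory} (Section~\ref{sec:ls}). In all but boundedly many time windows, the response of the chain to a field is determined by its autocorrelation. This is a fluctuation--dissipation relation.
\item \emph{Stable states cannot be found} (Section~\ref{sec:query}). An algorithm that makes $o(n)$ matrix--vector products cannot find a stable TAP solution, except for the replica symmetric one. Glauber dynamics is close in relative entropy to such an algorithm.
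\item \emph{The view from one spin} (Section~\ref{sec:cavity}). We condition on the trajectories of all the other spins. The remaining spin then follows an explicit process with memory, up to a polynomially small error. This step never compares two runs of the chain, so it is unaffected by chaos. The memory is nonnegative over lags up to $c\log n$, which lets us use monotone couplings. Section~\ref{sec:marg} combines these three parts to prove marginal stability.
\item \emph{A renewal equation} (Section~\ref{sec:recovery}). The correlation satisfies $\mu(t)\approx\int_0^tk(t,s)\mu(s)\,ds$, with small relative error as soon as $|\mu|\gg n^{-1/2}$. The kernel is essentially nonnegative, and by \eqref{eq:key} it has mass above $1$ at most times.
\end{itemize}

\subsection{Related work}

Rajaraman \& Wu \cite{RW25} determined the correlation reached by Glauber dynamics for $\beta<1$, assuming a modified log-Sobolev inequality for the SK model. There has since been much progress on SK mixing at high temperature \cite{Wan26,OAI26}, while worst-case mixing is exponentially slow for large $\beta$ \cite{Sel25}. At the posterior temperature, Paliy \& Sohn \cite{PS26} proved rapid mixing within a phase for large $\lambda$, from a start that already has correlation at least $C/\lambda$. Bandeira, El Alaoui \& R\"odder \cite{BER26} proved rapid mixing under strong side information. Random starts were analyzed by Gheissari, Grant \& Yu \cite{GGY26} for a strong spherical spike, and by Das \& Schramm \cite{DS26} for tensor PCA with annealing and averaging. Other algorithms are known to achieve optimal estimation \cite{MV21,LFW23} and posterior sampling \cite{Li26} above the threshold.

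The single-spin process is the usual object of dynamical mean-field theory \cite{SZ82,MPV87}. It has been derived rigorously on bounded time intervals \cite{BG97,Gru96,DGPZ25}; see \cite{Sza26} for a recent physics derivation for Glauber dynamics in equilibrium. That small entropy production forces a fluctuation--dissipation relation is an idea of Cugliandolo, Dean \& Kurchan \cite{CDK97}. Our version uses the forward--backward decomposition of Lyons \& Zheng \cite{LZ88}. Sarao Mannelli et al.\ \cite{SBC20} predicted recovery thresholds for Langevin dynamics by testing the stability of marginal states in the direction of the signal, and \eqref{eq:key} is a criterion of that kind.

Section~\ref{sec:query} is closest to the work of Huang \& Sellke \cite{HS25}. They showed that stable local optima are not found by low-degree polynomials in the SK model, or by spherical Langevin dynamics in bounded time. We borrow the idea of following the output along a continuous perturbation of the disorder. We also use Bolthausen's conditioning method \cite{Bol14}, and Stein-type identities in the spirit of \cite{Cha10}.

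\subsection{Open problems}

\parhead{Optimality at every signal strength.} The constant $5/4$ enters only through the last inequality in Section~\ref{sec:opt}.
\begin{problem}
Does Theorem~\ref{th:opt} hold for all $\lambda>1$? Does the chain sample from the posterior in $O(n\log n)$ updates?
\end{problem}

\parhead{Sparse graphs.} Our description of a single spin uses the fact that each interaction is weak.
\begin{problem}
Does Theorem~\ref{th:weak} hold for the posterior of the two-community block model with bounded average degree?
\end{problem}

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item The parameters $\beta>0$ and $\lambda\ge0$ are fixed. The letters $c,K$ denote positive constants that may change from line to line. All times lie in $[0,T]$, where $T$ is an integer with $\log^2n\le T\le n^{o(1)}$. The Euclidean norm is $|\cdot|$.
\item We write $Y\prec a$ or $Y=\Op(a)$ if $\Pr[|Y|>n^\eps a]\le n^{-D}$ for all fixed $\eps,D>0$ and large $n$. In particular, $T\prec1$.
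\item Replacing $x_i$ by $v_ix_i$ and $W_{ij}$ by $v_iv_jW_{ij}$, we take $v=\one$, except in Section~\ref{sec:escape}.
\item The local fields are $y(t)=Mx(t)$, and paths are right-continuous. For an interval $I$, define the \emph{innovation} and its variance by
\[
N_i(I)=\sum_u\big(x_i(u)-\tanh\beta y_i(u)\big),\qquad V_i(I)=\sum_u\sech^2\beta y_i(u),
\]
where $u$ runs over the rings of $i$ in $I$. Let $V=\frac1n\sum_iV_i$.
\item The empirical \emph{autocorrelation} and \emph{response} are
\[
C(t,s)=\ip{x(t)}{x(s)},\qquad R(t,I)=\beta\ip{x(t)}{N(I)}\quad\text{for }I\subset[0,t].
\]
\end{itemize}

\begin{fact}\label{fact:basic}
We have $\|M\|_{\rm op}\le\lambda+3$ with probability $1-e^{-cn}$, and $\max|W_{ij}|\prec n^{-1/2}$. Each clock rings $\Op(1)$ times. Uniformly over times $t$ and intervals $I,J$:
\begin{enumerate}
\item there are $n|I|+\Op(1+\sqrt{n|I|})$ rings in $I$, and the mean square number of rings per site in $I$ is $|I|+|I|^2+\Op(n^{-1/2})$;
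\item $\ip v{N(I)}\prec n^{-1/2}$, and $\ip{x(t)}{N(I)}\prec n^{-1/2}$ if $I\subset(t,T]$;
\item $\ip{N(I)}{N(J)}=V(I\cap J)+\Op(n^{-1/2})$.
\end{enumerate}
\end{fact}
\begin{proof}
The claims about $W$ and the clocks are standard. Given $W$ and the clocks, each error in items 2 and 3 is a sum of $\Op(n)$ martingale differences of size $\Op(1/n)$. There are polynomially many distinct choices of $t,I,J$, so Azuma's inequality and a union bound apply.
\end{proof}

\begin{fact}\label{fact:exp}
Let $a(t)\in[-2,2]^n$ be deterministic. From any start, $\E\exp(\sum_i\int a_i\,dN_i)\le\exp(2\int|a(t)|^2dt)$.
\end{fact}
\begin{proof}
By Hoeffding's lemma a ring of $i$ contributes a factor of at most $e^{a_i^2/2}\le1+2a_i^2$. Now average over the clocks.
\end{proof}

We quote three results.

\begin{fact}\label{fact:cited}
Let $\lambda>1$. The largest eigenvalue of $M$ tends to $\lambda+1/\lambda$ in probability \cite{FP07}. The equation defining $q_*$ has exactly one positive solution \cite{DAM17}. Finally, for any law $\nu$ on $\R$, the monotone coupling of $Y\sim\nu$ and $Z\sim\cN(0,1)$ satisfies $\E(Y-Z)^2\le2\,\mathrm{KL}(\nu\,\|\,\cN(0,1))$ \cite{Tal96}.
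\end{fact}

\parhead{Replica symmetric solutions.} A random variable $X$ is \emph{replica symmetric} if $X\sim\cN(\beta\lambda\mu,\beta^2q)$, where $\mu=\E\tanh X$ and $q=\E\tanh^2X$.

\begin{lemma}\label{lem:rs}
Let $X$ be replica symmetric.
\begin{enumerate}
\item If $\lambda\mu=0$, then $X=0$ or $\beta^2\E\sech^4X\ge1$.
\item If $\beta=\lambda>1$ and $\mu\ne0$, then $|\mu|=q=q_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, the Gaussian Poincar\'e inequality gives $q=\Var\tanh X\le\beta^2q\,\E\sech^4X$. In the second, assume $\mu>0$ and let $\theta=\mu/q$. Given $|X|$, the sign of $X$ has mean $\tanh\theta|X|$. Hence $\E[\tanh X\tanh\theta X]=\mu=\theta\,\E\tanh^2X$. For $\theta\ne1$, the function $\tanh\theta x-\theta\tanh x$ has a fixed nonzero sign on $x>0$. So $\theta=1$, and then $q=q_*$.
\end{proof}

\section{Properties of locally stationary trajectories}\label{sec:ls}

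Local stationarity in \cite{LMRRW24} comes from the bound $\log(1/\pi_{\min})\le Kn$. We use this bound pathwise. Fix $M$ with $\|M\|_{\rm op}\le\lambda+3$. From any start, the law of the trajectory has density at most $e^{Kn}$ with respect to that of the stationary chain.

Define $\widehat N$ in the same way as $N$, but with the old spin $x_i(u-)$ in place of the new one. Then
\begin{equation}\label{eq:lz}
x(t)-x(s)=N((s,t])-\widehat N((s,t]).
\end{equation}
The stationary chain run backwards is again Glauber dynamics, and $\widehat N$ is its innovation.

\parhead{Fluctuation equals dissipation at most times.} Call an integer $j$ \emph{$(L,\eps)$-balanced} if
\[
\big|R(t,(s,t])-\beta(1-C(t,s))\big|\le\eps\qquad\text{for all }s\le t\text{ within distance }L\text{ of }j.
\]

\begin{lemma}\label{lem:fdt}
For all $L,\eps$ there is $K(L,\eps)$ such that, with probability $1-o(1)$, all but $K(L,\eps)$ integers in $[0,T]$ are $(L,\eps)$-balanced.
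\end{lemma}
\begin{proof}
By \eqref{eq:lz}, the difference to be bounded is $\beta\ip{x(t)}{\widehat N((s,t])}$. By Fact~\ref{fact:basic} it suffices to bound it by $\eps/2$ when $s,t$ are multiples of $1/n$. In the stationary chain, condition on the trajectory after time $t$. Fact~\ref{fact:exp} for the reversed chain shows that the bound fails with probability at most $e^{-cn}$, where $c=c(L,\eps)$. So it fails on $k$ given disjoint intervals with probability at most $e^{-ckn}$ for the stationary chain, and $e^{Kn-ckn}$ for ours. Take $k=\lceil2K/c\rceil$ and a union bound. Then no $k$ disjoint intervals fail, so $O(kL)$ integers are unbalanced.
\end{proof}

\parhead{The projection on the past moves slowly.} Let $\Delta=1/\lceil n^{1/10}\rceil$, and call its multiples \emph{grid times}. For an integer $s\ge0$, let $P_s$ be the orthogonal projection on the span of $\one$ and of the vectors $x(u),y(u)$ at grid times $u\le s$. Set $P_s=0$ for $s<0$.

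\begin{lemma}\label{lem:energy}
With probability $1-o(1)$, for every integer $s\in[0,T]$,
\[
\sum_{s\le j<T}\ \sup_{t\in[j,j+1]}\|P_s(x(t)-x(j))\|^2\le K.
\]
\end{lemma}
\begin{proof}
Condition on the trajectory up to time $s$, which fixes $P_s$. Fix multiples $t_j\in[j,j+1]$ of $1/n$. For the stationary chain and any vectors $a_j$,
\[
\E\exp\Big(\sum_ja_j\cdot(x(t_j)-x(j))\Big)\le\exp\Big(8\sum_j|a_j|^2\Big).
\]
For entries of size at most $1$ this follows from \eqref{eq:lz}, Cauchy--Schwarz and Fact~\ref{fact:exp}. A larger entry $a$ adds at most $2|a|\le2a^2$ to the exponent.

The vector $Y=(P_s(x(t_j)-x(j)))_j$ lies in a fixed space of dimension $d=o(n)$. Averaging over Gaussian $(a_j)$ in that space, with covariance $I/32$, gives $\E e^{|Y|^2/64}\le2^{d/2}$. For our chain, therefore, $|Y|^2\le K'n$ with probability $1-e^{-n}$. There are $e^{o(n)}$ choices of $s$ and $(t_j)$, and Fact~\ref{fact:basic} handles the times in between.
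\end{proof}

\section{Warmup: Stable TAP solutions are hard to find}\label{sec:query}

Let $\widetilde W$ be $W$ with independent $\cN(0,2/n)$ entries on the diagonal. A \emph{$k$-query algorithm} knows $v$, adaptively multiplies $\widetilde W$ by $k$ vectors, and outputs $m\in[-1,1]^n$. It may use randomness and unlimited computation.

Call $m$ \emph{$(\eta,\theta)$-forbidden} if it is an $\eta$-TAP solution, $\Pl(m)\le1-\theta$, and the empirical law of the entries of $X(m)$ is at $1$-Wasserstein distance at least $\theta$ from $\cN(\beta\lambda\ip\one m,\beta^2\|m\|^2)$.

\begin{theorem}\label{th:query}
For every $\theta>0$ there is $\eta>0$ such that, for large $n$, every $\eta n$-query algorithm outputs an $(\eta,\theta)$-forbidden vector with probability at most $e^{-\eta n}$.
\end{theorem}

\begin{corollary}\label{cor:query}
For these $\eta,\theta$ and fixed $L$, with probability $1-o(1)$ no vector $m_{t,L}$ with integer $t\le T$ is $(\eta,\theta)$-forbidden.
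\end{corollary}
\begin{proof}
Modify the chain by replacing $Wx(t)$ with $\widetilde Wx(t')$, where $t'$ is $t$ rounded down to a multiple of $n^{-1/2}$. This is an $o(n)$-query algorithm, so it produces a forbidden vector with probability at most $2Te^{-\eta n}$. Changing the field at a ring by $h$ costs at most $\beta^2h^2/2$ in relative entropy, and the mean square change is $O(n^{-1/2})$. So the true chain has relative entropy $O(T\sqrt n)=o(n)$ with respect to the modified one. Now use $\mathbb P(A)\le(\mathrm{KL}(\mathbb P\|\mathbb Q)+\log2)/\log(1/\mathbb Q(A))$.
\end{proof}

We reduce Theorem~\ref{th:query} to a statement about one coordinate. A \emph{causal system} consists of a standard Gaussian vector $\gamma\in\R^k$, an independent variable $\omega$, and orthonormal random variables $e_1,\dots,e_k$, where $e_s$ is a function of $(\omega,\gamma_1,\dots,\gamma_{s-1})$. The next lemma is proved at the end of the section.

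\begin{lemma}\label{lem:causal}
In a causal system, let $a\in\R^k$ with $|a|\le1$, and let $\kappa,\chi\in\R$. Put
\[
m=a\cdot e,\qquad b=\E[m\gamma],\qquad r=b-\chi a,\qquad X=\kappa+\beta(a\cdot\gamma+r\cdot e).
\]
Suppose $\|m-\tanh X\|_{L^2}\le\eta$, $|\chi-\beta\E\sech^2X|\le\eta$, and $\beta^2\E\sech^4X\le1-\theta$. If $\eta$ is small in terms of $\beta$ and $\theta$, then $|r|\le K(\beta,\theta)\,\eta^{1/4}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:query}]
Suppose the claim fails for some $\theta$, with $\eta$ arbitrarily small and $n$ arbitrarily large. Make $m$ the last query. Orthonormalize the queries for $\ip\cdot\cdot$, replacing a redundant query by a new direction, to get $e_1,\dots,e_k$. Given the first $s-1$ answers, the compression of $\widetilde W$ to the complement of $e_1,\dots,e_{s-1}$ still has its original law. So there are vectors $\gamma_s\sim\cN(0,I_n)$, each independent of $e_1,\dots,e_s$ and of all earlier randomness, with
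\[
\widetilde We_s=\gamma_s+\sum_{j<s}\big(\ip{\gamma_j}{e_s}-\ip{\gamma_s}{e_j}\big)e_j+(\sqrt2-1)\ip{\gamma_s}{e_s}e_s .
\]
The numbers $\ip{\gamma_s}{e_j}$ with $j\le s$ are independent $\cN(0,1/n)$. Outside an event of probability $e^{-2\eta n}$, the triangular matrix they form and the diagonal of $\widetilde W$ have operator norm $O(\sqrt\eta)$, and the matrix with columns $\gamma_s$ has norm at most $2\sqrt n$. Let $a_s=\ip{e_s}m$, $b_s=\ip{\gamma_s}m$, $\kappa=\beta\lambda\ip\one m$ and $\chi=\beta(1-|a|^2)$. Then $|a|\le1$, $|b|\le2$, and
\begin{equation}\label{eq:cond}
\Big\|X(m)-\kappa\one-\beta\sum_s\big(a_s\gamma_s+(b_s-\chi a_s)e_s\big)\Big\|=O(\sqrt\eta).
\end{equation}

By pigeonhole there is an event $\mathcal E$ of probability at least $e^{-\eta'n}$, with $\eta'=O(\eta\log\frac1\eta)$, on which these bounds hold and $m$ is forbidden, the triple $(a,b,\kappa)$ is within $\sqrt\eta$ of a fixed $(\bar a,\bar b,\bar\kappa)$, and the empirical law of $X(m)$ lies in a fixed set of Wasserstein diameter $\theta/4$.

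Condition on $\mathcal E$ and pick a uniformly random coordinate $i$. The scalars $e_{s,i}$ are orthonormal random variables. By the chain rule and convexity of relative entropy,
\[
\sum_s\E\,\mathrm{KL}\big(\mathrm{Law}(\gamma_{s,i}\mid e_{1,i},\dots,e_{s,i},\gamma_{1,i},\dots,\gamma_{s-1,i})\,\big\|\,\cN(0,1)\big)\le\frac1n\log\frac1{\Pr[\mathcal E]}\le\eta'.
\]
Generate the sequence $e_{1,i},\gamma_{1,i},e_{2,i},\dots$ in this order. Use auxiliary randomness for each $e_{s,i}$, and obtain $\gamma_{s,i}$ by monotone coupling from a fresh standard Gaussian $\gamma_s^\circ$. Then $(\gamma^\circ_s,e_{s,i})_s$ is a causal system, and $\sum_s\E(\gamma_{s,i}-\gamma_s^\circ)^2\le2\eta'$ by Fact~\ref{fact:cited}.

The vector $(\E[m_i\gamma_{s,i}])_s$ is within $\sqrt\eta$ of $\bar b$. Replacing $\gamma_{s,i}$ by $\gamma^\circ_s$ moves it by at most $\sqrt{2\eta'}$. Replacing $m_i$ by $\sum_s\bar a_se_{s,i}$ then moves it by at most $\sqrt\eta$, by Bessel's inequality. So by \eqref{eq:cond}, the variable $X$ of Lemma~\ref{lem:causal}, formed from $\bar a$, $\bar\kappa$ and $\chi=\beta(1-|\bar a|^2)$, is within $O(\sqrt{\eta'})$ of $X(m)_i$ in $L^2$. The lemma applies with parameters $O(\sqrt{\eta'})$ and $\theta/2$. It shows that the distance from the law of $X(m)_i$ to $\cN(\bar\kappa,\beta^2|\bar a|^2)$ tends to $0$ with $\eta$. But this distance is at least $\theta/2$ by the choice of $\mathcal E$.
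\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:causal}]
For $\eps\in[0,1]$ we build a second copy $(\gamma',e')$ with the same $\omega$, such that
\[
\E[\gamma\gamma'^\top]=(1-\eps)\Theta,\qquad\text{where }\Theta=\E[ee'^\top].
\]
We realize it as $\gamma=\zeta+\xi$ and $\gamma'=\zeta+\xi'$ with independent Gaussian vectors $\zeta,\xi,\xi'$, where $\zeta$ has covariance $(1-\eps)\Theta$. This is not circular. The block of $\Theta$ on indices below $s$ determines the joint law of $(e_j,e_j')_{j\le s}$. The next block of $\Theta$ is the Gram matrix of the variables $\E[e_j\mid\zeta,\omega]$, so it lies between $0$ and $I$. At $\eps=0$ the copies coincide. By induction $\Theta$ is continuous in $\eps$, because each $e_s$ can be approximated in $L^2$ by bounded functions continuous in $\gamma$.

Write $\delta Y=Y-Y'$, and let $\Sigma=2(I-(1-\eps)\Theta)$. Then $\delta\gamma$ is Gaussian with covariance $\Sigma$ and independent of $(\zeta,\omega)$. Also
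\[
\E[\delta m\,\delta\gamma]=\Sigma b,\qquad\Sigma\succeq2\eps I,\qquad\Sigma-2\eps I\preceq\E[\delta e\,\delta e^\top]\preceq\Sigma .
\]
Let $D,U,S$ be the $L^2$ norms of $\delta m$, $a\cdot\delta\gamma$ and $r\cdot\delta\gamma$. So $U\le D+\sqrt{2\eps}$ and $\|r\cdot\delta e\|_{L^2}\le S$. By the mean value theorem, up to an error of $2\eta$ in $L^2$,
\begin{equation}\label{eq:lin}
\delta m=\varphi\,(a\cdot\delta\gamma+r\cdot\delta e),
\end{equation}
where $\varphi=\beta\sech^2\widetilde X$ for some $\widetilde X$ between $X$ and $X'$.

Let $\varphi_0=\E[\beta\sech^2X\mid\zeta,\omega]$. It is independent of $\delta\gamma$, its mean is within $\eta$ of $\chi$, and its $L^2$ norm is at most $1-\theta/2$. The copies are conditionally independent and identically distributed given $(\zeta,\omega)$, so $\|\varphi-\varphi_0\|_{L^2}\le K(D+\eta)$. As both variables are bounded, $\|\varphi-\varphi_0\|_{L^4}\le K\sigma$, where $\sigma=\sqrt{D+\eta}$. Using \eqref{eq:lin} and H\"older's inequality,
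\begin{align*}
S^2=(b-\chi a)^\top\Sigma r&=\E\big[(\delta m-\chi\,a\cdot\delta\gamma)(r\cdot\delta\gamma)\big]\le(1-\tfrac\theta2+K\sigma)S^2+K\sigma US+2\eta S,\\
D&\le(1-\tfrac\theta2+K\sigma)U+\beta S+2\eta .
\end{align*}
Hence there is $D_0=D_0(\beta,\theta)>0$ such that $D\le D_0$ implies first $S\le K(\sigma U+\eta)$ and then $D\le K(\sqrt\eps+\eta)$. Since $D$ is continuous in $\eps$ and vanishes at $0$, these bounds hold for all $\eps\le\eta$. At $\eps=\eta$ they give $\sqrt{2\eta}\,|r|\le S\le K\eta^{3/4}$.
\end{proof}

\section{The dynamics seen from one spin}\label{sec:cavity}

\subsection{The single-spin process}

\begin{definition}
Fix a trajectory of the chain and a function $h:[0,T]\to\R$. Let $\gamma\sim\cN(0,I_n)$, and put $\sg(a)=\gamma\cdot a/\sqrt n$ for $a\in\R^n$. The \emph{single-spin process} $\sx$ starts from a uniform sign. At the rings of a rate-one clock it is resampled with mean $\tanh\beta\sy(t)$, where
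\[
\sy(t)=h(t)+\sg(x(t))+\int_0^t\sx(s-)\,R(t,ds).
\]
We write $\sN$ for its innovation, $\sE^h$ for expectation over this process with the trajectory held fixed, $\sE=\sE^{\lambda\mu}$, and $\Phi_t[h]=\sE^h\sx(t)$.
\end{definition}

We always couple such processes by using the same clock and the same uniform variable at each ring. If two fields differ by $\eps$ at a ring, the new spins differ with probability at most $\beta\eps/2$. In particular, changing $h$ and the values $R(t,I)$ by at most $\eps$, and each $x(t)$ by at most $\eps$ in norm, changes the path $\sx$ with probability $\Op(\eps)$.

Let $\sx^{s,\pm}$ be the process with an extra ring at time $s$ whose outcome is $\pm1$, and define
\begin{equation}\label{eq:rho}
\rho^h(t,s)=\tfrac\beta2\,\sE^h\big[\sech^2(\beta\sy(s))\,(\sx^{s,+}(t)-\sx^{s,-}(t))\big]\in[-\beta,\beta].
\end{equation}
Differentiating the likelihood of the outcomes and applying the Mecke formula to the clock gives
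\begin{equation}\label{eq:resp}
\frac d{d\theta}\Phi_t[h+\theta f]\Big|_{\theta=0}=\beta\,\sE^h\Big[\sx(t)\int_0^tf\,d\sN\Big]=\int_0^t\rho^h(t,s)f(s)\,ds .
\end{equation}
By symmetry $\Phi_t[0]=0$, so $\Phi_t[h]=\int_0^1\int_0^t\rho^{\theta h}(t,s)h(s)\,ds\,d\theta$.

\begin{lemma}\label{lem:cavity}
Let $F$ be a fixed locally Lipschitz function, with polynomially bounded gradient, of the spin, field and cumulative innovation at finitely many times. Uniformly in those times and in $t$,
\begin{align}
\frac1n\sum_iF(x_i,y_i,N_i)-\sE F(\sx,\sy,\sN)&\prec n^{-1/4},\label{eq:lln}\\
\mu(t)-\Phi_t[\lambda\mu]&\prec n^{-1/2}+n^{-1/4}\Big(\int_0^t|\mu|\Big)^{1/2}.\label{eq:fine}
\end{align}
\end{lemma}
\begin{proof}
\emph{One site given the others.} The \emph{record} of a site consists of its initial spin, ring times and outcomes. Fix $i$. Let $\mathcal C_i$ be generated by the other records and by the entries of $W$ outside row and column $i$. For $j\ne i$ let $y^i_j=y_j-M_{ij}x_i$. A superscript $i$ marks quantities computed from these fields, with site $i$ left out. They are $\mathcal C_i$-measurable and within $\Op(n^{-1/2})$ of the originals. So we may assume they satisfy Fact~\ref{fact:basic}.

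Let $p(\sigma\mid y)=e^{\beta\sigma y}/2\cosh\beta y$ and $w=(W_{ij})_{j\ne i}$. Given $\mathcal C_i$, the joint density of $w$ and the record of $i$, relative to Lebesgue measure, the law of the clock and counting measure, is proportional to
\[
e^{-n|w|^2/2}\prod_{\text{rings }u\text{ of }i}p(x_i(u)\mid y_i(u))\ \prod_{j\ne i}\ \prod_{\text{rings }u\text{ of }j}\frac{p(x_j(u)\mid y_j^i(u)+M_{ij}x_i(u))}{p(x_j(u)\mid y_j^i(u))}.
\]
Put $a_j=\beta\int_0^Tx_i\,dN^i_j$ and change variables to $\gamma_j=\sqrt n\,(w_j-a_j/n)$. Restrict to the event that $i$ has at most $T\log^2n$ rings and $\max|\gamma_j|\le\log^2n$. It fails with probability $n^{-\omega(1)}$, both for the chain and for the single-spin process. Since $x_i^2=1$, Taylor expansion shows that the logarithm of the double product is
\[
\sum_jM_{ij}a_j-\frac{\beta^2}{2n}\sum_j\gamma_j^2\,V_j^i([0,T])+\Op(n^{-1/2}).
\]
Moreover,
\[
-\tfrac n2|w|^2+\sum_jM_{ij}a_j=-\tfrac12|\gamma|^2+\tfrac12\|a\|^2+\lambda\ip\one a .
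\]
The path $x_i$ has $\Op(1)$ jumps. So by Fact~\ref{fact:basic}, up to $\Op(n^{-1/2})$, we have $\|a\|^2=\beta^2V^i([0,T])$, $\ip\one a=0$, and
\[
y_i(t)=\lambda\mu^i(t)+\frac{\gamma\cdot x^i(t)}{\sqrt n}+\ip{x^i(t)}a=\lambda\mu^i(t)+\sg(x^i(t))+\int_0^tx_i(s)\,R^i(t,ds).
\]
Hence the conditional law of $\gamma$ and the record has density proportional to
\[
\exp\Big(-\frac{\beta^2}{2n}\sum_j(\gamma_j^2-1)V^i_j([0,T])+\Op(n^{-1/2})\Big)
\]
with respect to the single-spin law $\sE^i$. Under $\sE^i$ this expression is $1+\Op(n^{-1/2})$ in $L^1$. So the two laws are $\Op(n^{-1/2})$ apart in total variation.

\emph{Averaging over sites.} Write the left side of \eqref{eq:lln} as $Z=\frac1n\sum_iZ_i$, where $Z_i=F(x_i,y_i,N_i)-\sE F\prec1$. We have just shown that $\E[Z_i\mid\mathcal C_i]\prec n^{-1/2}$. Also $Z$ is within $\Op(n^{-1/2})$ of its $\mathcal C_i$-measurable version $Z^i$. Therefore, for each integer $p\geq 1$,
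\[
\E Z^{2p}=\frac1n\sum_i\E[Z_iZ^{2p-1}]\prec n^{-1/4}\,\E(|Z|+n^{-1/4})^{2p-1}.
\]
By H\"older's inequality, $Z\prec n^{-1/4}$.

For \eqref{eq:fine}, let $\varrho=n^{-1/2}+\int_0^t|\mu|$ and $Z_i=(x_i(t)-\Phi_t[\lambda\mu])/\sqrt\varrho$. Leaving out site $i$ changes $\mu$ by $1/n$ and $\rho^h$ by $\Op(n^{-1/2})$. So it changes $\Phi_t[\lambda\mu]$ by $\Op(n^{-1/2}\varrho)$ and $\varrho$ by $\Op(1/n)$. It follows that $\E[Z_i\mid\mathcal C_i]\prec n^{-1/4}$ and $Z_i(Z-Z^i)\prec n^{-1/2}+n^{-1/4}|Z|$. The same moment bound holds, and again $Z\prec n^{-1/4}$. Uniformity in time follows from a union bound over multiples of $n^{-2}$ and Fact~\ref{fact:basic}.
\end{proof}

Combining \eqref{eq:resp} and \eqref{eq:lln},
\begin{equation}\label{eq:Rrho}
R(t,I)=\int_I\rho^{\lambda\mu}(t,s)\,ds+\Op(n^{-1/4}).
\end{equation}

\subsection{The memory is nonnegative}

\begin{lemma}\label{lem:pos}
Let $A=2\beta+1$. Uniformly over all $h$ and all $s<t$,
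\[
\rho^h(t,s)\ge\beta e^{-(t-s)}\,\sE^h\sech^2\beta\sy(s)-\Op(n^{-1/4})\,e^{A(t-s)} .
\]
\end{lemma}
\begin{proof}
Let $\nu(\ell)$ be the largest negative part of $R(t,I)$ over all $t$ and intervals $I\subset[t-\ell,t]$. Let $s=t_0<t_1<\cdots$ be the rings from $s$ on. If $\sx^{s,+}\ge\sx^{s,-}$ before $t_k$, then the difference of their fields at $t_k$ is at least $-2\sum_{j<k}\nu(t_k-t_j)$. So the order is broken by time $s+\ell$ with probability at most
\[
\psi(\ell)=\beta\,\E\sum_{j<k,\ t_k\le s+\ell}\nu(t_k-t_j)=\beta\int_0^\ell(1+\ell-u)\,\nu(u)\,du .
\]
With probability $e^{-(t-s)}$ there is no ring in $(s,t]$. Thus \eqref{eq:rho} gives the claimed bound with error term $\beta\psi(t-s)$. By \eqref{eq:Rrho}, $\nu(\ell)\le\Op(n^{-1/4})+\beta\int_0^\ell\psi$. Let $\nu_*=\sup_\ell e^{-A\ell}\nu(\ell)$. Then $\psi(\ell)\le2\beta\nu_*e^{A\ell}/A$, so $\nu_*\le\Op(n^{-1/4})+2\beta^2\nu_*/A^2$. Hence $\nu_*\prec n^{-1/4}$.
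\end{proof}

\subsection{One spin in an equilibrium bath}

We next solve the single-spin process when the fluctuation--dissipation relation holds exactly. A \emph{bath} is a continuous positive semidefinite kernel $B$ on $\R^2$ with constant diagonal $B_0\le1$, such that $B(t,\cdot)$ is nondecreasing on $(-\infty,t]$ and tends to $0$ at $-\infty$. Let $z$ be a centered Gaussian process with covariance $B$, and let $H\in\R$. The process $\sx_{\sigma,s}$ equals $\sigma\in\{\pm1\}$ up to time $s$, and is then resampled at the rings of a clock with field
\begin{equation}\label{eq:bath}
\sy(t)=H+z(t)+\beta\int_{-\infty}^t\sx(u)\,d_uB(t,u).
\end{equation}
This dynamics is monotone in the field and in the past of the spin. Let $d_H(s,t)=\frac12\E[\sx_{+,s}(t)-\sx_{-,s}(t)]$.

\begin{lemma}\label{lem:bath}
As $s\to-\infty$, both $\sx_{+,s}(t)$ and $\sx_{-,s}(t)$ converge almost surely to the same limit $\sx(t)$. It satisfies
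\[
\E\sx(t)=\tanh\beta H,\qquad\Cov(\sx(s),\sx(t))=\sech^2(\beta H)\,d_H(s,t)\quad\text{for }s\le t.
\]
Suppose next that $H$ is random, independent of $z$ and of the updates, and that $B(t,s)=\E\Cov(\sx(s),\sx(t)\mid H)$. Then $B(t,s)$ depends only on $|t-s|$, and $\beta^2\E\sech^4\beta H\le1$.
\end{lemma}
\begin{proof}
\emph{Uniqueness.} Both limits exist by monotonicity. Condition on the clock, and pick rings $s_1,\dots,s_J\le t$ with $B(s_j,s_k)\le1/J$ for $j\ne k$. Let $s$ precede all of them. At times $u\ge s_j$, the spins before $s_j$ contribute at most $\beta B(u,s_j)$ to the field in absolute value. So $\sx_{+,s}(t)$ is at most the value that $\sx_{-,s}(t)$ takes when $z$ is replaced by $z+2\beta B(\cdot,s_j)$. By the Cameron--Martin formula and Cauchy--Schwarz,
\[
\E[\sx_{+,s}(t)-\sx_{-,s}(t)]\le\E\Big[\sx_{-,s}(t)\cdot\frac1J\sum_j\big(e^{2\beta z(s_j)-2\beta^2B_0}-1\big)\Big]\le\frac K{\sqrt J}.
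\]
So the limits agree, and $d_H(s,t)\to0$ as $s\to-\infty$.

\emph{The Gibbs law.} Start at time $s$ from an independent sign with mean $\tanh\beta H$. For $t\ge s$, define a function on $[t,\infty)$ by
\[
z^t=z+\beta\int_{-\infty}^t(\sx(u)-\sx(t))\,d_uB(\cdot,u).
\]
After time $t$, the spin evolves as $\sx_{\sx(t),t}$ driven by $z^t$. We claim that, given the clock, $\sx(t)$ has mean $\tanh\beta H$, and $z^t$ is independent of it with the law of $z$. The pair does not change between rings. At a ring $t$, let $w=z^{t-}+\beta\sx(t-)B(\cdot,t)$. The pair $(\sx(t-),w)$ has density proportional to $e^{\beta\sx(t-)(H+w(t))}$ with respect to counting measure times the law of $z$, and the field is $H+w(t)$. So the update resamples the spin from its conditional law given $w$. Since $z^t=w-\beta\sx(t)B(\cdot,t)$, the claim follows. Sending the starting time to $-\infty$ gives the mean and the covariance.

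\emph{Translation invariance.} Given the rings $t_1<t_2<\cdots$ in $(s,t]$, the mean of $\sx_{\pm,s}(t)$ depends on $B$ only through the entries $B(t_j,t_k)$. Its derivative in each off-diagonal entry is bounded by a constant. Indeed, derivatives in the fields insert bounded innovations, as in \eqref{eq:resp}, and the derivative in a covariance is a second derivative in the fields. By linear interpolation, for two baths with the same diagonal,
\[
|d_H(s,t)-\widetilde d_H(s,t)|\le K\iint_{s<u<u'<t}|B(u',u)-\widetilde B(u',u)|\,du\,du' .
\]
Let $\widetilde B$ be a time shift of $B$. Both satisfy $B(t,s)=\E[\sech^2(\beta H)\,d_H(s,t)]$. So $f(\ell)=\sup_{|t-s|\le\ell}|B-\widetilde B|$ obeys $f(\ell)\le K\ell\int_0^\ell f$, and $f=0$.

\emph{Plefka's inequality.} Let $\bar z$ and $\bar\sx$ be averages over $[0,L]$. Let $\sigma^2=\Var\bar z=\E\Var(\bar\sx\mid H)>0$ and $k(t)=\Cov(z(t),\bar z)\ge0$. Then $\Cov(\sx(t),\bar z\mid H)$ is the derivative of $\E[\sx(t)\mid H]$ under the shift $z\mapsto z+\eps k$. By the Gibbs law, raising $H$ to $H'$ on $[t-b,t]$ raises the mean of $\sx(t)$ by exactly $(\tanh\beta H'-\tanh\beta H)(1-d_{H'}(0,b))$. So, by monotonicity,
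\[
\Cov(\sx(t),\bar z\mid H)\ge\beta\sech^2(\beta H)\,(1-d_H(0,b))\min_{[t-b,t]}k .
\]
The function $k$ is unimodal, has average $\sigma^2$ on $[0,L]$, and satisfies $\max k\le2k(0)\le2\sigma^2$. Hence the minimum above has average at least $(1-2b/L)\sigma^2$ over $t\in[0,L]$. By Cauchy--Schwarz,
\[
\sigma^2\ge\E\Cov(\bar\sx,\bar z\mid H)^2/\sigma^2\ge(1-2b/L)^2\,\sigma^2\beta^2\,\E[\sech^4(\beta H)(1-d_H(0,b))^2].
\]
Divide by $\sigma^2$, and let $L\to\infty$ and then $b\to\infty$.
\end{proof}

\section{Marginal stability of Glauber dynamics}\label{sec:marg}

By a diagonal argument, there are events $\cG_n$ of probability $1-o(1)$ on which each high-probability statement so far holds for large $n$, with $\prec$ read as a factor $n^{o(1)}$. Here $F$, $L$, $\eps$ and $\theta$ range over countable dense families. This section is about deterministic sequences of outcomes in $\cG_n$, with $n\to\infty$ along a subsequence.

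\begin{definition}
A sequence of integer times $t_n$ with $t_n\to\infty$ and $T-t_n\to\infty$ is \emph{quiet} if, for all $L$ and $\eps$, $t_n$ is eventually $(L,\eps)$-balanced, and for every $b$,
\begin{equation}\label{eq:quiet}
\lim_{a\to\infty}\limsup_{n\to\infty}\ \sup_{|t|\le b}\|P_{t_n-a}(x(t_n+t)-x(t_n))\|=0 .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:select}
Let $\eta>0$, and let $S_n$ contain at least an $\eta$ fraction of the integers in an interval $J_n\subset[0,T]$, where $|J_n|\to\infty$. Then some sequence $t_n\in S_n$ is quiet.
\end{lemma}
\begin{proof}
Let $D_a(j)=\sup_{t\in[j,j+1]}\|P_{j-a}(x(t)-x(j))\|^2$. By Lemma~\ref{lem:energy}, its sum over any $a$ consecutive integers $j$ is at most $K$. Discard $t\in J_n$ if $D_{2^k}(t+j)>K'2^{-k/2}$ for some $|j|\le k\le\log_2|J_n|$. By Markov's inequality this removes at most an $\eta/2$ fraction, if $K'$ is large. Let $L_n\to\infty$ slowly, and also discard the times that are within $L_n$ of an end of $J_n$ or are not $(L_n,1/L_n)$-balanced. By Lemma~\ref{lem:fdt} these are an $o(1)$ fraction. Any remaining $t_n\in S_n$ will do.
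\end{proof}

\begin{proposition}\label{prop:limit}
Every quiet sequence has a subsequence for which there are a real random variable $X$ and a function $B$ decreasing to $0$ with the following properties. Let $\mu_\infty=\E\tanh X$ and $q=\E\tanh^2X$.
\begin{enumerate}
\item Locally uniformly, $\mu(t_n+t)\to\mu_\infty$ and $C(t_n+t,t_n+s)\to q+B(|t-s|)$.
\item As $n\to\infty$ and then $L\to\infty$, the vector $m=m_{t_n,L}$ satisfies $\|m-\tanh X(m)\|\to0$, and the empirical law of $X(m)$ converges to the law of $X$.
\item In the same limit, $\Phi_{t_n}[\lambda\mu\one_{[0,t_n-L]}]\to\E\tanh(X-\beta\lambda\mu_\infty)$.
\item Either $\beta^2\E\sech^4X=1$, or $\beta^2\E\sech^4X<1$ and $X$ is replica symmetric.
\end{enumerate}
\end{proposition}
We call $(X,B)$ a \emph{local limit}.

\begin{proof}
Shift time so that $t_n=0$. We say that a quantity is \emph{negligible} if it tends to $0$ as $n\to\infty$ and then $a\to\infty$.

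\emph{The bath.} By Fact~\ref{fact:basic} we may assume that $C$ converges locally uniformly to a Lipschitz kernel, also written $C$. Since $t_n$ is balanced, $R(t,(s,t])\to\beta(1-C(t,s))$. By Lemma~\ref{lem:pos} and \eqref{eq:Rrho}, $C(t,\cdot)$ is nondecreasing on $(-\infty,t]$.

We may also assume that $\|P_{-a}x(0)\|^2$ has a limit $q_a$ for each $a$. These limits decrease to some $q$, and $\|(P_{-a}-P_{-a'})x(0)\|^2\to q_a-q_{a'}$ for $a'\ge a$. So by \eqref{eq:quiet}, up to a negligible error that is uniform in $a'$,
\[
C(t,-a)=\ip{P_{-a}x(t)}{x(-a)}\approx\ip{P_{-a'}x(0)}{P_{-a'}x(-a)}.
\]
The right side tends to $q$ as $a'\to\infty$, again by \eqref{eq:quiet}. Thus $C(t,-\infty)=q$ for every $t$. The kernel $B=C-q$ is the limit of the Gram kernels of the vectors $(I-P_{-a})x(t)$. So it is a bath.

\emph{The distant memory is constant in time.} Define vectors
\[
o(t)=\int_{u\le t}x(u)\,R(t,du),\qquad g(t)=y(t)-\lambda\mu(t)\one-o(t).
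\]
In this paragraph, integrals over the whole past are replaced by Riemann sums on the grid. By \eqref{eq:Rrho}, the weights in such a sum have total size $O(T)$, and the replacement changes the integral of any one spin by $\Op(\Delta)$. So \eqref{eq:lln} matches the inner products of the vectors $x,o,g$ with their single-spin counterparts up to $n^{-c}$. In particular $\ip{g(u)}{g(u')}=C(u,u')+O(n^{-c})$. Gaussian integration by parts, \eqref{eq:resp} and \eqref{eq:Rrho} give, with the same error,
\begin{equation}\label{eq:adj}
\ip{g(u)}{x(t)}\approx\sE[\sg(x(u))\,\sx(t)]=\int_{s\le t}\rho^{\lambda\mu}(t,s)\,C(s,u)\,ds\approx\ip{x(u)}{o(t)}.
\end{equation}
Let $f$ be the restriction of $R(t,\cdot)-R(0,\cdot)$ to times before $-a$. Put $r=\int x\,df$ and $r'=\int g\,df$. Both lie in the range of $P_{-a}$, and their norms agree up to $n^{-c}$. By \eqref{eq:adj}, $\ip r{o(t)-o(0)}=\ip{r'}{x(t)-x(0)}+O(n^{-c})$. Write $o(t)-o(0)=r+\tilde o(t)-\tilde o(0)$, where $\tilde o$ is the contribution of times after $-a$. Then
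\[
\|r\|\le\|P_{-a}(x(t)-x(0))\|+\|P_{-a}(\tilde o(t)-\tilde o(0))\|+O(n^{-c}).
\]
As $n\to\infty$, $\tilde o(t)$ approaches $\beta\int_{-a}^tx(u)\,d_uB(t,u)$ in norm. By \eqref{eq:quiet}, for any fixed $b\geq|t|$, the vector $P_{-a}\tilde o(t)$ is within $2\beta B(t,-b)$ of $\beta(1-q)P_{-a}x(0)$, up to a negligible error. Letting $b\to\infty$ shows that $\|r\|$ is negligible. Hence so is $\sE(\int\sx\,df)^2$.

\emph{The limit of the single-spin process.} Let
\[
H_a=\lambda\mu(0)+\sg(P_{-a}x(0))+\int_{u\le-a}\sx(u)\,R(0,du),\qquad z_a(t)=\sg((I-P_{-a})x(t)).
\]
Since $\one$ is in the range of $P_{-a}$, the difference $\mu(t)-\mu(0)$ is negligible. We have therefore shown that
\[
\sy(t)=H_a+z_a(t)+\beta\int_{-a}^t\sx(u)\,d_uB(t,u),
\]
up to an error that is negligible in probability. This holds at fixed times and at the rings in any bounded interval. The variables $H_a$ are tight, because $\sE\sy(0)^2=\|Mx(0)\|^2+o(1)$. For $u\le-a$ we have $\|(I-P_{-a})x(u)\|^2\le K\Delta$. So with probability $1-o(1)$, $H_a$ equals a function of $P_{-a}\gamma$ and of the randomness of the site before time $-a$. That function is independent of $z_a$ and of the later updates.

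Pass to a subsequence along which $H_a$ converges in law to some $H$, and let $X=\beta H$. For every $b$, the spin is asymptotically sandwiched between the processes $\sx_{\pm,-b}$ of \eqref{eq:bath}. By Lemma~\ref{lem:bath}, the finite-dimensional laws of $(\sx,\sy)$ converge to those of the equilibrium process with the independent random field $H$. By \eqref{eq:lln}, so do the empirical laws of $(x_i,y_i)$.

\emph{Conclusion.} We get $\mu(t)\to\E\tanh X$ and $C(t,s)=\E\tanh^2X+\E\Cov(\sx(s),\sx(t)\mid H)$. Letting $s\to-\infty$ gives $q=\E\tanh^2X$, so the second part of Lemma~\ref{lem:bath} applies. This proves item 1 and the inequality $\beta^2\E\sech^4X\le1$.

In the equilibrium process, the time averages of $\sx$ and $z$ tend to $\tanh X$ and $0$, since covariances decay. By \eqref{eq:bath}, the time average of $\beta\sy$ tends to $X+\beta^2(1-q)\tanh X$. This is item 2. The convergence holds in Wasserstein distance because $\|X(m)\|$ is bounded, so Corollary~\ref{cor:query} gives item 4. Finally, removing the external field on $(-L,0]$ replaces $H$ there by $H-\lambda\mu_\infty$. The same sandwich then gives item 3.
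\end{proof}

\mainmarg*
\begin{proof}
Suppose that for every $L_0$ the conclusion fails on $\cG_n$ for infinitely many $n$. Let $L_0\to\infty$ along such outcomes, and use Lemma~\ref{lem:select} to choose a quiet sequence of failing times. Its local limit has $\beta^2\E\sech^4X=1$, by item 4 of Proposition~\ref{prop:limit} and Lemma~\ref{lem:rs}. By item 2, some fixed $L\geq 1/\eps$ works at these times for large $n$, a contradiction.
\end{proof}

Here is the rigorous form of \eqref{eq:key}.

\begin{corollary}\label{cor:super}
Let $\lambda>1$ and $1/\lambda<\beta\le\lambda$. There are an integer $L\ge2$ and $\delta\in(0,1)$ such that every local limit with $|\mu_\infty|\le\delta$ satisfies $\beta\lambda(1-q-B(L))\ge1+2\delta$.
\end{corollary}
\begin{proof}
First consider a local limit with $\mu_\infty=0$. If $X=0$, then $\beta\lambda(1-q)=\beta\lambda>1$. Otherwise, Proposition~\ref{prop:limit} and Lemma~\ref{lem:rs} give
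\[
\beta\lambda(1-q)\ge\beta^2\E\sech^2X>\beta^2\E\sech^4X=1 .
\]
Now suppose that for every $k$ the claim fails with $L=k$ and $\delta=1/k$. By item 1 of Proposition~\ref{prop:limit}, we can find $n\ge k$, an outcome in $\cG_n$, and an interval of length $k$ on which $|\mu|\le2/k$ and $\beta\lambda(1-C(t,s))\le1+3/k$. Lemma~\ref{lem:select} gives a quiet sequence in the middle thirds of these intervals. Its local limit has $\mu_\infty=0$ and $\beta\lambda(1-q)\le1$, which we have just excluded.
\end{proof}

\section{Recovery in the spiked Wigner model}\label{sec:recovery}

In this section $\lambda>1$ and $1/\lambda<\beta\le\lambda$, and $L,\delta$ are given by Corollary~\ref{cor:super}. Integrals are truncated at time $0$.

\subsection{A renewal equation for the correlation}

We compute $\Phi_t[\lambda\mu]$ by first switching on the field before time $t-L$, and then the rest. Let $h_1=\lambda\mu\one_{[0,t-L]}$ and $h_2=\lambda\mu\one_{(t-L,t]}$, and define
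\[
k(t,s)=\lambda\int_0^1\rho^{\theta h_1}(t,s)\,d\theta\quad(s\le t-L),\qquad k(t,s)=\lambda\int_0^1\rho^{h_1+\theta h_2}(t,s)\,d\theta\quad(s>t-L).
\]
Let $k_+$ and $k_-$ be its positive and negative parts. By \eqref{eq:resp}, \eqref{eq:fine} and Lemma~\ref{lem:pos},
\begin{gather}
\mu(t)=\int_0^tk(t,s)\mu(s)\,ds+\xi(t),\qquad\xi(t)\prec n^{-1/2}+n^{-1/4}\Big(\int_0^t|\mu|\Big)^{1/2},\label{eq:renew}\\
|k(t,s)|\le\beta\lambda,\qquad k_-(t,s)\le n^{-1/5}e^{A(t-s)}.\label{eq:kbound}
\end{gather}
These bounds fail with probability $n^{-\omega(1)}$. The next lemma says that positive solutions grow exponentially.

\begin{lemma}\label{lem:grow}
There are $c,\omega>0$ such that the following holds on $\cG_n$ for large $n$. First, $k(t,s)\ge c$ whenever $t-s\le2$. Second, let $1\le s\le u$, and let $f$ be positive on $[s-L,u]\cap[0,T]$ with
\begin{equation}\label{eq:supersol}
f(t)\ge(1-\delta/4)\int_{t-L}^tk_+(t,r)f(r)\,dr
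\end{equation}
for $t\in[s,u]$. If $\mu=o(1)$ on $[s,u]$, then $f(u)\ge ce^{\omega(u-s)}\int_{s-1}^sf$. If $f=|\mu|$, then
\[
f(u)\ge c\min\Big\{1,\ e^{\omega(u-s)}\int_{s-1}^sf\Big\}.
\]
\end{lemma}
\begin{proof}
We have $\sE\sy(s)^2\le K$. So with probability at least $1/2$, both $|\sy(s)|$ and the number of rings in $[t-L,t]$ are bounded. Passing to the field $h_1+\theta h_2$ changes the likelihood of such paths by a bounded factor, and changes $\sy(s)$ by at most $\lambda$. Hence $\sE^{h_1+\theta h_2}\sech^2\beta\sy(s)\ge c$, and Lemma~\ref{lem:pos} gives the first claim.

Let $\alpha\in(0,\delta)$ be a small constant. Cut time into cells of length $L$. Call a cell \emph{good} if $|\mu|\ge\alpha$ throughout it, or if $\int_{t-L}^tk(t,r)\,dr\ge1+\delta$ for every $t$ in it. We claim that for every $\eta>0$, any $\ell$ consecutive cells include at most $\eta\ell+K(\eta)$ bad ones. If not, Lemma~\ref{lem:select} gives a quiet sequence of left endpoints of bad cells. If its local limit has $|\mu_\infty|>\alpha$, these cells are eventually good. If $|\mu_\infty|\le\alpha$, then $|h_2|\le2\lambda\alpha$, and \eqref{eq:Rrho} and Corollary~\ref{cor:super} give
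\[
\int_{t-L}^tk(t,r)\,dr\ge\lambda R(t,(t-L,t])-KL^2\alpha-o(1)\ge1+2\delta-KL^2\alpha-o(1).
\]
For small $\alpha$ the cells are again good. This proves the claim.

By \eqref{eq:supersol} and the first claim, $\inf_{[r,r+1]}f\ge c\int_{r-1}^rf$ within $[s,u]$. Let $b_j$ be the infimum of $f$ on the $j$th cell inside $[s,u]$. Then $b_1\ge c^{2L}\int_{s-1}^sf$ and $b_j\ge c^Lb_{j-1}$. On a good cell of the second kind, $b_j\ge(1+\delta/2)\min\{b_{j-1},b_j\}$, and so $b_j\ge(1+\delta/2)b_{j-1}$. Good cells of the first kind do not occur if $\mu=o(1)$, and give $b_j\ge\alpha$ if $f=|\mu|$. Choose $\eta$ with $(1+\delta/2)^{1-\eta}c^{L\eta}>1$ and multiply these inequalities.
\end{proof}

\subsection{The correlation escapes the noise}\label{sec:escape}

Let $t_1=\lfloor c_1\log n\rfloor$, with $c_1>0$ so small that $\Lambda=e^{(A+\beta\lambda+1)t_1}\le n^{1/100}$. By \eqref{eq:renew}, $|\mu(t)|\le\Op(n^{-1/2})+(\beta\lambda+1)\int_0^t|\mu|$. Gronwall's inequality gives
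\begin{equation}\label{eq:early}
\sup_{t\le t_1}|\mu(t)|\prec\Lambda n^{-1/2}.
\end{equation}
We show that $\mu$ has chosen a sign by time $t_1$. Write $\bar\mu(s)=\int_{s-1}^s|\mu|$.

\begin{lemma}\label{lem:escape}
With probability $1-o(1)$, $\mu$ has a constant nonzero sign on $[t_1/2,t_1]$, and for all $t\in[t_1-1,t_1]$ and $s\in[1,t_1]$,
\[
|\mu(t)|\ge n^{-1/2+c},\qquad|\mu(t)|\ge c\,e^{\omega(t_1-s)/2}\,\bar\mu(s).
\]
\end{lemma}
\begin{proof}
In this proof $v$ is random again, and all times are at most $t_1$. Let $\mathcal D$ be generated by $W$ and the records up to time $t_1$. Define $N^0$ and $V^0$ in the same way as $N$ and $V$, but with the fields $Wx$. They are $\mathcal D$-measurable. By \eqref{eq:early}, they differ from the originals by $\Op(\Lambda n^{-1/2})$ at each site.

\emph{Step 1: a positive solution.} Define a $\mathcal D$-measurable step function $\Gamma$ recursively, and then a vector $w$, by
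\[
\Gamma(t)=1+\beta\lambda\Big\langle x(t'),\int_0^{t'}\Gamma\,dN^0\Big\rangle,\qquad w=\beta\lambda\int_0^{t_1}\Gamma\,dN^0,
\]
where $t'$ is $t$ rounded down to the grid. By \eqref{eq:Rrho}, \eqref{eq:kbound} and \eqref{eq:early}, for $I\subset[0,t]$ we have $\beta\lambda\ip{x(t)}{N^0(I)}=\int_Ik_+(t,s)\,ds+\Op(\Lambda n^{-1/5})$. Summing over grid intervals,
\[
\Gamma(t)=1+\int_0^tk_+(t,s)\Gamma(s)\,ds+\Op\Big(\Lambda n^{-1/10}\sup_{[0,t]}|\Gamma|\Big).
\]
By Gronwall's inequality $|\Gamma|\le2\Lambda$. So the error term is $o(1)$, $\Gamma\ge1/2$, and $\max|w_i|\prec\Lambda$. Fact~\ref{fact:basic} also gives
\begin{equation}\label{eq:w}
\ip{x(t)}w=\Gamma(t)-1+e(t),\qquad\ip w{N^0([0,t])}=\beta\lambda\int_0^t\Gamma\,dV^0+Y(t),
\end{equation}
with $\mathcal D$-measurable errors $e\prec\Lambda n^{-1/10}$ and $Y\prec\Lambda^2n^{-2/5}$. On $\cG_n$, Lemma~\ref{lem:grow} applies to $\Gamma$ and gives
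\begin{equation}\label{eq:Gamma}
\Gamma(t)\ge ce^{\omega t},\qquad\int_0^{t-a}\Gamma\le Ke^{-\omega a}\,\Gamma(t)\ \ (a\ge0),\qquad\Gamma(s)\le K\Gamma(t)\ \ (s\le t+2).
\end{equation}
The last bound follows from the second and from $\Gamma(s)\le2+\beta\lambda\int_0^s\Gamma$.

\emph{Step 2: the ratio $f=\mu/\Gamma$ stabilizes.} Up to time $t_1$, equation \eqref{eq:renew} remains true with $k_+$ in place of $k$. Thus $f(t)=\int_0^tp(t,s)f(s)\,ds+\xi(t)/\Gamma(t)$, where $p(t,s)=k_+(t,s)\Gamma(s)/\Gamma(t)$ has mass $1-(1+o(1))/\Gamma(t)$. Let $Z_0=t>Z_1>\cdots$ be the Markov chain with transition density $p$, killed with the missing mass. Then
\[
f(t)=\E\sum_j\xi(Z_j)/\Gamma(Z_j).
\]
By \eqref{eq:Gamma}, $p\le K$, the jumps have exponential tails, and $p(t,s)\ge c$ for $t-s\le2$. Since $p\le K$, the chain visits each unit interval $O(1)$ times in expectation. Let $f_*=\sup|f|$. By \eqref{eq:Gamma}, $\xi(t)/\Gamma(t)\prec(n^{-1/2}+n^{-1/4}f_*^{1/2})e^{-\omega t/2}$. It follows that $f_*\prec n^{-1/2}$.

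Start the chain anywhere above a level $b\ge t_1/4$. It is killed above $b$ with probability at most $n^{-c}$, and its undershoot below $b$ has exponential tails. Moreover, its first position below $b$ has density at least $c$ on $[b-1,b]$. Indeed, with constant probability it visits $(b,b+K]$, then reaches $(b,b+1]$ by steps of length between $1/2$ and $1$, and from there $p\ge c$ applies.

Now couple two chains started in $[t_1/2,t_1]$ in rounds. In each round, let $b$ be one less than the lower position, and run both chains until they pass $b$. They can be made to meet with probability at least $c$ in each round. So they meet above $t_1/4$ with probability $1-n^{-c}$. The visits above $t_1/4$ contribute $\Op(n^{-1/2}e^{-\omega t_1/8})$ to $f$. Hence, for some $c_2>0$,
\begin{equation}\label{eq:stab}
|f(t)-f(t_1)|\le n^{-1/2-c_2}\qquad\text{for }t\in[t_1/2,t_1].
\end{equation}

\emph{Step 3: $f(t_1)$ is not too small.} We use the randomness of $v$ given $\mathcal D$. Its conditional law is proportional to $e^{U(v)}$, where $U$ is the log-likelihood ratio of the records under the matrices $M$ and $W$. By \eqref{eq:early} and Azuma's inequality, $U\prec\Lambda^2$. If the chain were run with $W$, then $v$ would be independent of $\mathcal D$. So Hoeffding's inequality and a change of measure give
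\begin{equation}\label{eq:subg}
\ip av\prec\Lambda n^{-1/2}\|a\|\qquad\text{for any $\mathcal D$-measurable vector }a.
\end{equation}

Let $\partial_i$ denote half the difference between the values at $v_i=1$ and $v_i=-1$. Expanding the likelihood of site $i$ and of the other sites,
\[
\partial_iU=\beta\lambda\int\mu\,dN_i^0+\beta\lambda\int x_i\,d\ip vN+\Op(1/n).
\]
This is $\Op(\Lambda n^{-1/2})$, so the same formula holds for $\tanh\partial_iU$. Expanding $N^0-N$ gives
\[
\ip wv=\beta\lambda\int\Gamma\,d\ip vN+\beta^2\lambda^2\int\Gamma\mu\,dV^0+\Op(\Lambda^3/n).
\]
By \eqref{eq:w}, the terms containing $\Gamma$ cancel in the difference:
\begin{equation}\label{eq:score}
\ip w{v-\tanh\partial U}=\beta\lambda\int(1-e)\,d\ip vN-\beta\lambda\int\mu\,dY+\Op(\Lambda^3/n)\prec n^{-1/2}.
\end{equation}
For the last bound, $\ip v{N([0,t_1])}\prec n^{-1/2}$ by Fact~\ref{fact:basic}. The terms with $e$ and $Y$ are $\Op(\Lambda^2n^{-3/5})$ and $\Op(\Lambda^3n^{-9/10})$, by \eqref{eq:subg} applied to the vectors $\int e\,dN^0$ and $\int x\,dY$.

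Fix a small $c_3>0$, and let $\eps=n^{-1/2-c_3}$ and $G=\ip{x(t_1)}w=\Gamma(t_1)-1+o(1)$. The event $\mathcal A=\{G\ge1,\ \max|w_i|\le n^{1/50}\}$ lies in $\mathcal D$ and has probability $1-o(1)$. Let $\zeta=\mu(t_1)/(\eps G)$ and $\psi=\arctan\zeta$. Conditioning on all coordinates of $v$ but one gives the identity
\[
\E\Big[\one_{\mathcal A}\,\psi\sum_iw_i(v_i-\tanh\partial_iU)\Big]=\E\Big[\one_{\mathcal A}\sum_iw_i\sech^2(\partial_iU)\,\partial_i\psi\Big].
\]
The left side is $\Op(\sqrt n)$ by \eqref{eq:score}. On the right, $\partial_i\psi=x_i(t_1)/(n\eps G(1+\zeta^2))+O((n\eps)^{-2})$. Multiplying by $\eps$, we get
\[
\E\frac{\one_{\mathcal A}}{1+\zeta^2}\prec\eps\sqrt n+n^{1/50}\Big(\frac1{n\eps}+\frac{\Lambda^2}n\Big)\le n^{-c}.
\]
So $|f(t_1)|\ge\eps/2$ with probability $1-o(1)$.

To finish, take $c_3<\min\{c_2,\omega c_1/8\}$. By \eqref{eq:stab}, $\mu=(1+o(1))f(t_1)\Gamma$ on $[t_1/2,t_1]$. With \eqref{eq:Gamma}, this gives all the claims for $s\ge t_1/2+1$. For smaller $s$, use $|\mu|\le f_*\Gamma$ and $f_*/|f(t_1)|\le n^{c_3+o(1)}\le e^{\omega(t_1-s)/2}$.
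\end{proof}

\subsection{Glauber dynamics achieves weak recovery}

\mainweak*
\begin{proof}
Item 1 follows from \eqref{eq:early}. For item 2, work on $\cG_n$ and on the event of Lemma~\ref{lem:escape}. By symmetry, assume $\mu>0$ on $[t_1/2,t_1]$. Set
\[
\ell=\frac{\log n}{10A},\qquad c_4=\min\Big\{\frac14,\frac\omega{40A}\Big\},\qquad s_*=\inf\{s:\bar\mu(s)\ge n^{-c_4}\}>t_1 .
\]
We claim that $\mu$ is positive and satisfies \eqref{eq:supersol} at all times $t\in[t_1,s_*+\ell]$. Suppose this holds on $[t_1,t)$. Lemmas~\ref{lem:grow} and~\ref{lem:escape} then give
\begin{equation}\label{eq:mono}
\bar\mu(t)\ge n^{-1/2+c},\qquad\bar\mu(t)\ge c\min\{1,e^{\omega(t-s)/2}\bar\mu(s)\}\quad\text{for }1\le s\le t-1 .
\end{equation}
In particular $\int_0^t|\mu|\prec\bar\mu(t)$. Let $t_0=\max\{t_1/2,t-\ell\}$. On $[t_0,t)$ we have $\mu>0$ and $k_-(t,\cdot)\le n^{-1/10}$. So by \eqref{eq:renew},
\[
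\int_{t-L}^tk_+(t,s)\mu(s)\,ds-\mu(t)\le|\xi(t)|+n^{-1/10}\int_0^t|\mu|+\beta\lambda\int_0^{t_0}|\mu| .
\]
The first two terms on the right are at most $n^{-c}\bar\mu(t)$ by \eqref{eq:mono}. So is the third, since $s\le t_0$ implies $\bar\mu(s)\le n^{-c_4}$ and $t-s\ge c\log n$. The integral on the left is at least $c\bar\mu(t)$. Hence \eqref{eq:supersol} holds at $t$ with room to spare. Since $\mu$ is a right-continuous step function, the same estimates hold just after $t$. This proves the claim.

By \eqref{eq:mono} with $s=t_1$, we have $s_*=O(\log n)$. Let $\cI=[s_*+\ell/2,s_*+\ell]$. For $t\in\cI$, Lemma~\ref{lem:grow} gives $\mu(t)\ge c\min\{1,e^{\omega\ell/2}n^{-c_4}\}=c$.
\end{proof}

\subsection{Glauber dynamics achieves optimal recovery}\label{sec:opt}

\mainopt*
\begin{proof}
We keep the event and the sign convention of the previous proof. Consider a local limit of times $t_n\in\cI$. Then $\mu_\infty>0$. We show that $\lambda^2\E\sech^4X<1$.

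Suppose instead that $\lambda^2\E\sech^4X=1$. Write $\mathsf m=\tanh X$, $p=\lambda^2q$ and $\theta=\E\mathsf m^4/q\le1$. Our assumption reads
\begin{equation}\label{eq:marginal}
\lambda^{-2}=1-2q+\theta q ,
\end{equation}
and so $p\le\lambda^2-1\le9/16$.

The old field cannot act against the spike. Precisely, Lemma~\ref{lem:pos} holds for all $h$, so the error bounds of the previous proof give $\Phi_{t_n}[\lambda\mu\one_{[0,t_n-L']}]\ge-o(1)$ for each fixed $L'$. By item 3 of Proposition~\ref{prop:limit}, $\E\tanh(X-\lambda^2\mu_\infty)\ge0$. With $\tau=\tanh(\lambda^2\mu_\infty)$, this gives
\[
\mu_\infty\ge\E\big[\tanh X-\tanh(X-\lambda^2\mu_\infty)\big]=\E\frac{\tau(1-\mathsf m^2)}{1-\tau\mathsf m}\ge\tau(1-q)+\tau^2(\mu_\infty-\E\mathsf m^3).
\]
Now $\lambda^2\mu_\infty(1-\tau^2)=(1-\tau^2)\artanh\tau\le\tau-\frac23\tau^3$. Dividing by $\tau$ and using $(\E\mathsf m^3)^2\le\theta q^2$,
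\[
\lambda^{-2}\ge1-q+\frac{2\tau^2}{3\lambda^2}-\tau\,\E\mathsf m^3\ge1-q-\frac38\,p\,\theta q .
\]
Comparing with \eqref{eq:marginal}, we get $\theta\ge(1+3p/8)^{-1}\ge128/155>0.81$.

On the other hand, Fact~\ref{fact:cited} and item 2 of Proposition~\ref{prop:limit} give
\[
\E[\mathsf m\artanh\mathsf m]=\lim\ip m{X(m)}\le(\lambda^2+1)q-\lambda^2q(1-q)=(1+p)q .
\]
The function $s\mapsto\artanh(\sqrt s)/\sqrt s$ is increasing and convex. Jensen's inequality under the weight $\mathsf m^2/q$ yields
\[
1+p\ge\frac{\artanh\sqrt\theta}{\sqrt\theta}>\frac{\artanh0.9}{0.9}=\frac{\log19}{1.8}>1.6 .
\]
This contradicts $p\le9/16$.

By Proposition~\ref{prop:limit} and Lemma~\ref{lem:rs}, every local limit in $\cI$ is therefore replica symmetric with $\mu_\infty=q=q_*$. Its Plefka parameter $\Pl_*=\lambda^2\E\sech^4X$ depends only on $\lambda$ and is below $1$. The first statement of the theorem follows, since otherwise Lemma~\ref{lem:select} would give a local limit with $\mu_\infty\ne q_*$.

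The stopping rule outputs the first $m_{t,L'}$, with $t$ an integer and $L'\le L_0$, that is an $\eta$-TAP solution and has $\Pl(m_{t,L'})\le(1+\Pl_*)/2$. For any $\eta>0$, it stops by the end of $\cI$ once $L_0$ is a large enough constant. Otherwise, letting $L_0\to\infty$, we would obtain a local limit in $\cI$ that violates item 2 of Proposition~\ref{prop:limit}. By Corollary~\ref{cor:query}, as $n\to\infty$ and then $\eta\to0$, every limit point of the empirical law of $X(m)$ for the output $m$ is replica symmetric with $\lambda^2\E\sech^4X<1$. By Lemma~\ref{lem:rs}, such a law has $|\E\tanh X|=\E\tanh^2X=q_*$. So a small enough constant $\eta$ gives accuracy $\eps$.
\end{proof}

\end{document}
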